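\documentclass[11pt]{article}

\usepackage{amsmath,latexsym}
\usepackage{amsfonts,amssymb}

\title{\bf A determination of the sweeping slope for six-sheeted coverings of the
sphere\footnote{2020 Mathematics Subject Classification: Primary 14H10, 14H30;
Secondary 14D23, 14H60}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\proof{\noindent{\rm\bf Proof:\quad}}
\def\qed{{\hfill{\large $\Box$}}\medskip}
\def\PP{\mathbb{P}}
\def\Aone{\mathbb{A}^1}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\symgp{\mathfrak{S}}
\def\fg{\mathfrak{g}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cY{\mathcal{Y}}
\def\sS{{\sf S}}
\def\Hbar{\overline{\cH}}
\def\Mbar{\overline{\cM}}
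\def\ad{\operatorname{ad}}
\def\ch{\operatorname{ch}}
\def\Gr{\operatorname{Gr}}
\def\Pic{\operatorname{Pic}}
\def\mult{\operatorname{mult}}
\def\ord{\operatorname{ord}}

\begin{document}
\maketitle

\begin{abstract}
The largest slope of a complete family of curves through a general six-sheeted
covering of the sphere of genus $g$ is shown to be $6+10/g$ when $g\ge10$ is
divisible by $5.$ For these genera, this solves the sweeping slope problem in the
first degree beyond those treated by Cornalba and Harris, Stankova, Deopurkar and Patel.
\end{abstract}

\section{Introduction}
Let $C$ be a smooth connected complex projective curve of genus $g\ge2.$ A covering
$C\to\PP^1$ of degree $d$ is {\em simple} if it has $2g+2d-2$ distinct branch points.
The simple coverings form the {\em Hurwitz space} $\cH_{d,g},$ which is irreducible and is
compactified by the space $\Hbar_{d,g}$ of admissible coverings. Let $\lambda$ and
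$\delta$ be the pullbacks to $\Hbar_{d,g}$ of the Hodge class and the total boundary class
of the moduli space $\Mbar_g$ of stable curves. The {\em slope} of a complete irreducible
curve $B$ in $\Hbar_{d,g}$ with $\lambda\cdot B>0$ is $\delta\cdot B/\lambda\cdot B.$

The {\em sweeping slope} $s_{d,g}$ is the supremum of the numbers $s$ such that a general
point of $\cH_{d,g}$ lies on a curve of slope at least $s.$ The {\em Sweeping Slope Problem}
asks for its value (see~\cite{P}). Curves of this kind were used by Harris and
Morrison~\cite{HM} to constrain the effective divisors on $\Mbar_g.$ Our result concerns
degree six.

\begin{theorem}\label{T1}
Let $g\ge10$ be divisible by $5.$ Then
$$s_{6,g}=6+\frac{10}{g}.$$
More precisely, every complete irreducible curve that meets a certain dense open subset of
$\cH_{6,g}$ satisfies $\delta\le(6+10/g)\lambda.$ A general point of $\cH_{6,g}$ lies on a
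curve of slope exactly $6+10/g$ whose stable curves have no separating nodes.
\end{theorem}

It follows, for these $g,$ that an effective divisor on $\Mbar_g$ of class
$a\lambda-\sum b_i\delta_i,$ with $a<(6+10/g)b_0,$ contains the locus of six-sheeted
coverings of the sphere.

In degree two, Cornalba and Harris~\cite{CH} showed that $s_{2,g}=8+4/g.$
Stankova~\cite{S} obtained $s_{3,g}=7+6/g$ for even $g,$ and Deopurkar and Patel~\cite{DP}
obtained $s_{3,g}=7+20/(3g+1)$ for odd $g.$ Patel~\cite{P} then proved that
$$
s_{4,g}=\frac{13}{2}+\frac{15}{2g}\quad(g\equiv3\bmod6),\qquad
s_{5,g}=\frac{31}{5}+\frac{44}{5g}\quad(g\equiv16\bmod20).
$$
We know of no earlier determination of $s_{d,g},$ in infinitely many genera, for any
$d\ge6.$ As in Patel's theorem, the congruence in Theorem~\ref{T1} is needed to construct
the divisors that give the upper bound, and we do not determine $s_{6,g}$ for the other
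residues.

The space $\cH_{6,10}$ dominates $\Mbar_{10},$ and for $g=10$ the theorem agrees with the
slope $7$ of $\Mbar_{10}$ that is known from the work of Tan~\cite{Tan} and of Farkas and
Popa~\cite{FP}. Recently Frengley and Vemulapalli~\cite{FV} have studied a different
question in degree six, namely which Tschirnhausen bundles occur.

\section{The bundles attached to a covering}\label{S2}
The method of Stankova and Patel has two parts. The upper bound comes from the divisors on
which the Tschirnhausen bundle, or the bundle of quadrics, fails to have its generic
splitting type. The lower bound comes from pencils that are written down by means of the
structure theorems for coverings of degree at most five. Those theorems present a covering
as a section of a vector bundle, and they do not extend to degree six.

We retain the first part, but replace the bundle of quadrics by the bundle attached to the
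partition $(3,3).$ Bundles attached to arbitrary partitions were studied by Castryck,
Vermeulen and Zhao~\cite{CVZ}. For the second part we use principal bundles for the group
$E_8,$ in Sections~\ref{S4} and~\ref{S5}. Throughout, $g$ is as in Theorem~\ref{T1} and
$b=2g+10.$

Slopes are unchanged by finite base change. We therefore order the branch points, pass to
Galois closures, and work on the smooth proper stack $\Hbar$ of admissible
$\symgp_6$-coverings~\cite{ACV}. Let $B$ be a smooth complete curve with a map to $\Hbar$
whose image is not contained in the boundary, and let
$$\cY\stackrel{f}{\longrightarrow}\cT\stackrel{\pi}{\longrightarrow}B$$
be the corresponding family. We write $\lambda$ and $\delta$ for their degrees on $B.$ Let
$\omega$ be the dualizing sheaf of $\pi,$ let $\sS$ be the sum of the $b$ branch sections,
and let $\psi=\omega\cdot\sS=-\sS^2.$

A node of a fibre of $\pi$ has a local equation $yz=s^t,$ and $t$ is its {\em thickness}.
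The node divides the fibre into two sides. The {\em inner side} is the one with $j\le b/2$
branch points, a tie being resolved once for each boundary divisor of $\Mbar_{0,b}.$ Let
$\sigma\in\symgp_6$ be the monodromy at the node. The symbol $\sum_\nu$ denotes a sum over all
nodes of all fibres of $\pi.$ We use the standard relations
\begin{equation}\label{e1}
\psi=\sum_\nu t\,\frac{j(b-j)}{b-1},\qquad \omega^2=-\sum_\nu t.
\end{equation}
A connected component of the six-sheeted covering of the inner side is a {\em tail} if it
has arithmetic genus $0$ and only one point over the node. Let $\eta$ be the sum of the
reciprocals of the lengths of those cycles of $\sigma$ that do not belong to tails.

Let $V_1$ and $V_2$ be the irreducible representations of $\symgp_6$ indexed by $(5,1)$ and
$(3,3).$ Both have dimension $5,$ and on $V_a$ a transposition has the eigenvalue $-1$ with
multiplicity $a.$ Let $\phi(y)=\{y\}(1-\{y\}),$ where $\{y\}$ is the fractional part of $y,$ and let
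$$\epsilon_a=\frac12\sum_\theta\phi(\theta),$$
where $e^{2\pi i\theta}$ runs over the eigenvalues of $\sigma$ on $V_a.$ For a cycle of length $m$
in a permutation representation, the analogous sum is $(m-1/m)/12.$

The sheaf $\cE_a=(f_*\cO_\cY\otimes V_a)^{\symgp_6}$ is flat over $B.$ On a smooth fibre it has
rank $5$ and degree $-ab/2.$ Thus $\cE_a\otimes L$ has Euler characteristic $0$ on the fibres
when the line bundle $L$ has fibre degree $ab/10-1.$ For every integer $N$ there is such an $L$
with degree $N$ on every inner side. Indeed, it exists on the smooth universal curve over
$\Mbar_{0,b},$ where these degrees can be adjusted independently by adding vertical divisors.

The first formula in the next lemma is due to Kokotov, Korotkin and Zograf~\cite{KKZ}; see
also~\cite{GK}.

\begin{lemma}\label{L1}
We have $\lambda=\psi/8-\sum_\nu t\epsilon_1$ and $\delta\le\sum_\nu t\eta.$ For $L$ as above,
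\begin{equation}\label{e2}
-\deg\det R\pi_*(\cE_a\otimes L)=\frac{a(5-a)}{40}\psi
+\sum_\nu t\left(\epsilon_a-\frac58+\frac52\Bigl(N+\frac12-\frac{aj}{10}\Bigr)^2\right).
\end{equation}
\end{lemma}
\proof Let $X$ be an $\symgp_6$-set of size $n$ on which a transposition has $a$ cycles of
length two, and consider the family of nodal curves $(\cY\times X)/\symgp_6.$ Its dualizing
sheaf is the pullback of $\omega$ twisted by the ramification divisor $R,$ and
$R\cdot\omega=a\psi,$ $R^2=-a\psi/2.$ A cycle of $\sigma$ of length $m$ gives a node of
thickness $t/m.$ By Mumford's relation, the Hodge class of this family therefore has degree
$a\psi/8-\sum_\nu t\epsilon,$ where $\epsilon$ is formed from the representation $\CC^X.$ Taking
$n=6$ gives the formula for $\lambda.$ It also gives the bound for $\delta,$ since tails are
contracted to smooth points in the stable model.

By Riemann--Roch, the determinant of cohomology of the pullback of $L$ has degree
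$$\frac a8\psi-\sum_\nu t\epsilon+\frac n2(L^2-L\cdot\omega)-\frac a2L\cdot\sS.$$
This is additive in the representation. Since $V_a$ is a difference of permutation
representations, it applies to $\cE_a\otimes L$ with $n=5.$ The class
$W=L-\omega/2-a\sS/10$ has degree $0$ on the fibres, and degree $w=N+1/2-aj/10$ on an inner side.
The fibres are trees, so $W^2=-\sum_\nu tw^2.$ Completing the square and using~(\ref{e1})
gives~(\ref{e2}). \qed

\begin{lemma}\label{L2}
There is a dense open subset $U$ of $\cH_{6,g}$ on which $H^0(\cE_a(ab/10-1))=0$ for $a=1,2.$
\end{lemma}
\proof By semicontinuity and irreducibility it suffices to find, for each $a,$ one admissible
covering and one $L$ with $H^0(\cE_a\otimes L)=0.$ Attach $b/10$ lines to a central line, each
at its point $\infty.$ To each of them attach five leaves, at the points $\zeta^i,$ where
$\zeta=e^{2\pi\sqrt{-1}/5}.$ The covering is trivial away from the leaves, and the leaf at $\zeta^i$
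carries two branch points with the same transposition $\tau_i.$ Give $L$ degree $-1$ on the
central line, $a$ on the middle lines and $0$ on the leaves. A section then vanishes on the
central line. On a middle line it is a $V_a$-valued polynomial of degree less than $a$ whose
value at $\zeta^i$ is fixed by $\tau_i.$

For $a=1$ take transpositions $\tau_i$ that generate $\symgp_6.$ The polynomial is then zero.

For $a=2$ label five of the six symbols by $\ZZ/5$ and take $\tau_i=(i+2,\,i+3).$ The omitted
symbol is not to be the same for all middle lines, so that the covering is connected. The
restriction of $V_2$ to $\symgp_5$ is the space of functions $h$ on the edges of the complete graph
on $\ZZ/5$ whose sum at each vertex is $0.$ The eigenvectors of the rotation are indexed by the
fifth roots of unity $z,$ and are given by
$$h(i-2,i+2)=(z+z^{-1})z^i,\qquad h(i-1,i+1)=-(z^2+z^{-2})z^i.$$
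If there is a nonzero polynomial $v+xw$ with the stated property then, by rotational symmetry,
there is one with $v$ and $w$ in distinct eigenlines. The vector $v+w$ is fixed by $\tau_0,$ so it is
annihilated by the linear forms
$$h(0,2)-h(0,3)\quad\mbox{and}\quad h(1,2)-h(1,3)+h(3,4)-h(2,4).$$
On the eigenvectors these forms take the values $(0,8)$ if $z=1,$ and
$(-(z^2+z^{-2})(z-z^{-1}),\,3)$ otherwise. No two of these five pairs are proportional, so $v=w=0.$
\qed

\section{The slope inequality}\label{S3}
Consider an $\symgp_6$-covering of $\PP^1,$ possibly disconnected, with $j$ simple branch points in
$\Aone$ and monodromy $\sigma$ at $\infty.$ The equivariant $V_a$-valued functions on it that are
regular over $\Aone$ form a free $\CC[x]$-module. The {\em degree} of such a function is its order
of growth in $x$ at $\infty.$ Choose a basis $h_1,\ldots,h_5$ for which the sum of the degrees
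$e_1,\ldots,e_5$ is least. We call the $e_i$ the {\em exponents} of $V_a.$

The leading coefficients of the $h_i$ at a point over $\infty$ are eigenvectors of $\sigma.$ They are
independent, for a relation in one eigenspace would allow a degree to be lowered. Hence the numbers
$\exp(2\pi\sqrt{-1}\,e_i)$ are the eigenvalues of $\sigma.$ The determinant of the basis vanishes to order
$a/2$ at each branch point, so $\sum e_i=aj/2.$ Clearly $e_i\ge0.$ Let
$$v_a=\frac12\sum_{i=1}^5\left(e_i-\frac{aj}{10}\right)^2.$$
For an integer $N$ we have $\phi(y)\ge(y-N)(N+1-y),$ with equality on $[N,N+1].$ Summing over the
exponents, with $N=\lfloor aj/10\rfloor,$ gives
\begin{equation}\label{e3}
v_a+\epsilon_a\ge\frac52\,\phi\!\left(\frac{aj}{10}\right).
\end{equation}
When $j=2$ the order $r$ of $\sigma$ is $1,2$ or $3,$ and the exponents of $V_2$ are respectively
$(0,0,0,1,1),$ $(0,0,\frac12,\frac12,1)$ and $(0,\frac13,\frac13,\frac23,\frac23).$ The exponents of $V_1$
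have sum $1.$ Thus~(\ref{e3}) is an equality in this case, and
\begin{equation}\label{e4}
v_1=\frac25-\epsilon_1,\qquad v_2=\frac35-\epsilon_2,\qquad v_1+v_2=\frac1r\qquad(j=2).
\end{equation}

Each node of a fibre of $\pi$ determines a boundary divisor of $\Hbar.$ We attach to the node the
exponents of the inner side of a general point of that divisor, with the node placed at $\infty.$ Let
$$\Theta_1=\frac1{10}\psi-\sum_\nu tv_1,\qquad \Theta_2=\frac3{20}\psi-\sum_\nu tv_2.$$

\begin{lemma}\label{L3}
If the image of $B$ meets $U,$ then $\Theta_1\ge0$ and $\Theta_2\ge0.$
\end{lemma}
\proof Take $N$ larger than every exponent. Locally on $\Hbar$ the complex $R\pi_*(\cE_a\otimes L)$
is given by a square matrix. Its determinant defines an effective divisor $A$ that is disjoint from
$U,$ and $A\cdot B$ is given by~(\ref{e2}).

Let $\Delta$ be a boundary divisor, and let $r$ be the order of its monodromy $\sigma.$ A node that
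belongs to $\Delta$ contributes $t/r$ to $\Delta\cdot B.$ We bound the multiplicity of $\Delta$ in $A$
on a transverse disc through a general point of $\Delta.$ Such a disc is obtained by plumbing. The
coverings of the two sides are kept fixed, and each node of the covering curve is replaced by $yz=s,$
with $y$ the coordinate on the inner side.

If $k\ge0$ and $e_i+k<N,$ then $x^kh_i$ is a section of $\cE_a\otimes L$ on the inner side, and it vanishes
to order $m=r(N-e_i-k)$ in $y.$ Regard it as independent of $s.$ Since $y=s/z,$ it vanishes modulo $s^m$
where the plumbing region meets the outer side. It therefore extends by zero to a section over
$\CC[s]/(s^m).$ These sections are independent at $s=0,$ so the order of the determinant is at least the
sum of the numbers $m.$ Now
$$\sum_{k\ge0}\max(y-k,0)=\frac12\left(y+\frac12\right)^2-\frac18+\frac12\phi(y)\qquad(y\ge0).$$
The multiplicity of $\Delta$ in $A$ is therefore at least
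$$r\left(v_a+\epsilon_a-\frac58+\frac52\Bigl(N+\frac12-\frac{aj}{10}\Bigr)^2\right).$$
After these multiples of the boundary divisors are subtracted from $A,$ what remains is effective, does not
contain the image of $B,$ and has degree $\Theta_a$ on $B.$ \qed

Let $\alpha=1-10/g,$ so that $\alpha\ge0.$ Since $(29-9\alpha)/40=(b-1)/4g,$ it follows from~(\ref{e1})
and Lemma~\ref{L1} that
\begin{equation}\label{e5}
\left(6+\frac{10}g\right)\lambda-\sum_\nu t\eta=\alpha\Theta_1+\Theta_2+\sum_\nu tc,
\end{equation}
where
$$c=\frac{j(b-j)}{4g}+\alpha(v_1+\epsilon_1)+v_2-7\epsilon_1-\eta.$$

\begin{lemma}\label{L4}
For every node $c\ge0,$ and $c=0$ when $j=2.$
\end{lemma}
\proof For $j=2,$ equation~(\ref{e4}) gives $c=2-7\epsilon_1-\epsilon_2-\eta.$ The triple
$(\epsilon_1,\epsilon_2,\eta)$ is $(0,0,2),$ $(\frac14,\frac14,0)$ or $(\frac29,\frac49,0),$ so $c=0.$

For a connected component of degree $d$ of the six-sheeted covering of the inner side, let $d^*=d-1/d$
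if it is a tail and $d^*=d$ otherwise. Then
\begin{equation}\label{e6}
7\epsilon_1+\eta=\sum d^*-5\epsilon_1.
\end{equation}
The first three columns of Table~\ref{Tab} give the nontrivial cycles of $\sigma,$ the value of $\epsilon_1,$
and the numbers $\theta$ for $V_2.$ The last of these are found from the character of $V_2,$ which is the
number of fixed $3$-subsets minus the number of fixed $2$-subsets.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|ccccccc}
$\sigma$ & $\epsilon_1$ & $\theta$ & $n=2$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$\\ \hline
none & $0$ & $0,0,0,0,0$ & $2$ & $3$ & $4$ & $5$ & $5^\dagger$ & & \\
$2$ & $\frac18$ & $0,0,0,\frac12,\frac12$ & $\frac32$ & $3$ & $4$ & $5$ & $\frac{11}2^\dagger$ & & \\
$3$ & $\frac29$ & $0,\frac13,\frac13,\frac23,\frac23$ & & $\frac83$ & $4$ & $5$ & $\frac{17}3^\dagger$ & $\frac{19}3$ & \\
$4$ & $\frac5{16}$ & $0,\frac14,\frac12,\frac12,\frac34$ & & & $\frac{15}4$ & $5$ & $\frac{23}4^\dagger$ & $\frac{13}2$ & \\
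$5$ & $\frac25$ & $0,\frac15,\frac25,\frac35,\frac45$ & & & & $\frac{24}5$ & $\frac{29}5^\dagger$ & $\frac{33}5$ & $\frac{36}5$\\
$6$ & $\frac{35}{72}$ & $0,\frac16,\frac12,\frac12,\frac56$ & & & & & $\frac{35}6$ & $\frac{20}3$ & $\frac{22}3$\\
$2,2$ & $\frac14$ & $0,0,0,\frac12,\frac12$ & & & $4$ & $5$ & $6$ & $\frac{13}2$ & \\
$3,2$ & $\frac{25}{72}$ & $0,\frac16,\frac13,\frac23,\frac56$ & & & & $5$ & $6$ & $\frac{20}3$ & \\
$2,2,2$ & $\frac38$ & $0,\frac12,\frac12,\frac12,\frac12$ & & & & & $6$ & $7$ & \\
$4,2$ & $\frac7{16}$ & $0,\frac14,\frac12,\frac12,\frac34$ & & & & & $6$ & $\frac{27}4$ & $\frac{15}2$\\
$3,3$ & $\frac49$ & $0,0,0,\frac13,\frac23$ & & & & & $6$ & $7$ & $\frac{22}3$
\end{tabular}
\caption{Eigenvalues of $\sigma,$ and lower bounds for $H.$}\label{Tab}
\end{table}

Suppose that $j\ge11.$ The table shows that $\epsilon_2\le2\epsilon_1.$ From~(\ref{e3}) and~(\ref{e6}),
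$$c\ge\frac{j(b-j)}{4g}+\frac52\phi\!\left(\frac j5\right)-(6-3\epsilon_1).$$
The first term increases with $g,$ and with $j$ for $j\le b/2.$ For $g=10$ and $j=11,\ldots,15$ the first two
terms have sums $\frac{45}8,6,\frac{49}8,6,\frac{45}8.$ This suffices, since $\epsilon_1\ge1/8$ when $j$ is
odd. If $j\ge16$ then $g\ge15,$ and the first term is at least $8-24/g>6.$

Now suppose that $j\le10.$ Let $Q=\frac12\sum e_i^2,$ formed from the exponents of $V_2,$ so that
$v_2=Q-j^2/10.$ By~(\ref{e3}), $v_1+\epsilon_1\ge j(10-j)/40.$ When this is substituted in $c$ the terms
involving $g$ cancel, and it remains to prove that
\begin{equation}\label{e7}
H:=Q-\frac{j(j-6)}8+5\epsilon_1\ \ge\ \sum d^*.
\end{equation}
We prove this for all coverings with $1\le j\le10.$

A covering with two or more components of degree greater than $1$ splits into two nontrivial parts, of
degrees $3,3$ or $4,2,$ having $j'$ and $j''$ branch points. The restrictions of $V_2$ to the corresponding
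subgroups are
$$[3]\otimes[3]\ \oplus\ [2,1]\otimes[2,1]\qquad\mbox{and}\qquad[3,1]\otimes[2]\ \oplus\ [2,2]\otimes[1,1].$$
The two parts have no common branch point in $\Aone,$ so the exponents of each tensor product are the sums of
those of its factors. In both cases this gives $Q=Q'+Q''+j'j''/4,$ where $Q'$ and $Q''$ belong to the
coverings in which one part is replaced by trivial sheets. Both sides of~(\ref{e7}) are therefore additive.

We may thus assume that there is just one nontrivial component, of degree $d$ and genus $\gamma.$ Let
$n=d+\gamma.$ By Riemann--Hurwitz, $n=1+(j+|\sigma|)/2,$ where $|\sigma|$ is $6$ minus the number of cycles of
$\sigma.$ Among multisets with given fractional parts and with sum $j,$ the value of $Q$ is least when no two
elements differ by more than $1.$ The remaining columns of Table~\ref{Tab} give the resulting value of $H,$ for
every $n\ge2$ that is at least the number of symbols moved by $\sigma$ and for which $j\le10.$

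Since $d\le\min(n,6),$ an entry that is at least $\min(n,6)$ proves~(\ref{e7}). If $\sigma$ is an $n$-cycle then
$d=n$ and the component is a tail, and the entry is $n-1/n,$ as required. There remain the five entries marked
with a dagger, and only when $d=6$ and $\gamma=0.$ Here $\sigma$ is an $m$-cycle with $1\le m\le5,$ and the entry is
$6-1/m.$

Let $z$ be a coordinate on the rational covering curve whose pole is a point of index $m$ over $\infty,$ and let
$z_1,\ldots,z_6$ be its conjugates. Then $m$ of the $z_i$ have degree $1/m$ and the others are bounded. The
conjugates of the polynomial $(z_1-z_2)(z_3-z_4)(z_5-z_6)$ span $V_2,$ so some exponent is at most $\min(1,3/m).$
Subject to this further condition, the multisets that minimize $Q$ are, for $m=1,\ldots,5,$
$$\textstyle(1,2,2,2,3),\quad(1,\frac32,2,2,\frac52),\quad(1,\frac43,\frac53,\frac53,\frac73),\quad
(\frac34,\frac54,\frac32,\frac32,2),\quad(\frac35,1,\frac65,\frac75,\frac95).$$
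Each of them gives $H=6.$ \qed

\section{The stack $\cB$}\label{S4}
Let $G$ be the complex simple group of type $E_8,$ with Lie algebra $\fg.$ Let the alternating group
$\Gamma$ on five symbols act on a second projective line $P$ as the rotation group of an icosahedron.
The points with nontrivial stabilizer form orbits $Q_2,Q_3,Q_5$ of sizes $30,20,12.$ Two known results are
required.

The first is due to Borovik~\cite{B}; see also~\cite{CG,LS,Lu}. {\em There is an embedding
$\rho\colon\Gamma\to G$ whose centralizer $Z$ is isomorphic to $\symgp_6.$ The elements of orders $2,3,5$ in
its image have connected semisimple centralizers, of types $D_8,$ $A_8$ and $A_4A_4$ respectively.}

Let $F_0$ be the trivial $G$-bundle on $P,$ made $\Gamma$-equivariant by $\rho.$ Let $\cB$ be the stack of
equivariant $G$-bundles on $P$ that have the same local type as $F_0$ at the three special orbits. The local
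type is constant in connected families. The stack $\cB$ is that of the torsors under a parahoric group scheme
on $P/\Gamma$ (see~\cite{DH}). The reductive quotients of its special fibres are the three centralizers, so
these fibres have no nontrivial characters. The second result is then a special case of Heinloth's
work~\cite[Theorems~2 and~3, Proposition~1]{H}. {\em The stack $\cB$ is smooth and connected, and
$\Pic\cB\cong\ZZ.$}

The tangent complex of $\cB$ at $F$ has cohomology $H^0(P,\ad F)^\Gamma$ and $H^1(P,\ad F)^\Gamma.$ Both vanish at
$F_0.$ They therefore have equal dimensions at every $F,$ and the determinant of the complex defines an
effective divisor $\cD$ on $\cB.$ For a family $F$ on $S\times P,$ with projection $p$ to $S,$ the equivariant
Riemann--Roch formula has the form
\begin{equation}\label{e8}
\ch\,(Rp_*\ad F)^\Gamma=\frac1{60}\,p_*\bigl(\ch(\ad F)\operatorname{td}(P)\bigr)+\sum_A\kappa_A\ch(A).
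\end{equation}
Here the $\kappa_A$ are constants, and $A$ runs over the eigenbundles of the stabilizers on the restrictions of
$\ad F$ to $S\times\{q\},$ for $q$ in the special orbits. Each $A$ is associated with a principal bundle for a
semisimple centralizer, so $c_1(A)=0.$

\begin{lemma}\label{L5}
The divisor $\cD$ is reduced and irreducible, and its complement is the classifying stack of $Z.$ For a suitable
isomorphism $Z\cong\symgp_6,$ the monodromy around $\cD$ is a transposition.
\end{lemma}
\proof By Grothendieck's theorem the bundle underlying a point $F$ of $\cB$ is induced from $\cO(1)$ by a
cocharacter $\xi,$ and $\ad F=\bigoplus_i\fg_i\otimes\cO(i).$ This bundle is homogeneous under the group $SL_2$
that acts on $P.$ Its automorphism group is an extension of the centralizer $K$ of $\xi$ by a unipotent group.
After conjugation, the binary icosahedral group therefore acts by the homogeneous action twisted by a
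homomorphism $\varphi$ to $K.$ Hence $\cB$ has only countably many points, and $\xi$ acts on $F$ by equivariant
automorphisms, with negative weights on $H^1(P,\ad F).$

If $\xi\ne0$ then $F$ lies in $\cD.$ If $\xi=0$ then $H^1(P,\ad F)=0,$ so $F$ is an open point, and $F=F_0$ since
$\cB$ is irreducible. This identifies the complement of $\cD.$ The complement has only constant units and has a
finite Picard group, so the components of $\cD$ form a basis of $\Pic\cB\otimes\mathbb{Q}.$ Thus $\cD$ is
irreducible.

By countability, $\cD$ has a dense point $F.$ It has codimension one, so its two invariant cohomology groups have
dimension one. The first is spanned by $\xi,$ and the second has a weight $-k,$ with $k\ge2.$ Normalize the
invariant form so that roots have square length $2.$ Apply~(\ref{e8}) to each summand of $\ad F.$ The terms from
the special orbits disappear from the following sum, because $\xi$ has trace zero on every representation of a
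semisimple centralizer. Thus
$$k=\sum_ii\,\chi\bigl(\fg_i\otimes\cO(i)\bigr)^\Gamma=\frac1{60}\sum_ii(i+1)\dim\fg_i=(\xi,\xi).$$
But $k$ is the value of a root on $\xi,$ so $k^2\le2(\xi,\xi).$ It follows that $k=2$ and that $\xi$ is a coroot.

The derived group of $K$ is then of type $E_7,$ and it commutes with the root subgroup $SL_2$ of $\xi.$ It contains
the image of $\varphi,$ since the binary icosahedral group is perfect. Consider the homogeneous extensions
$$0\longrightarrow\cO(-1)\longrightarrow W_s\longrightarrow\cO(1)\longrightarrow0,\qquad s\in H^1(P,\cO(-2)).$$
Induce them to $G$ by the root subgroup and twist the action by $\varphi.$ This gives a deformation of $F$ in $\cB$
with nonzero Kodaira--Spencer class, which is therefore versal. The derivative of the equation of $\cD$ at $s=0$ is
the bracket of $\xi$ with this class. It is nonzero, so $\cD$ is reduced.

For $s\ne0$ the family of equivariant $SL_2$-bundles $W_s$ becomes constant when a square root of $s$ is extracted.
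The monodromy around $\cD$ therefore has order at most two. If it were even, the sign character of $Z$ would extend
to a line bundle of order two on $\cB,$ which is impossible. It is thus a transposition or a product of three
disjoint transpositions, and these two classes are exchanged by an outer automorphism of $\symgp_6.$ \qed

We fix such an isomorphism. A map $u\colon S\to\cB$ now gives an unramified six-sheeted covering of the complement of
$u^{-1}(\cD).$ Let $\cN$ be the stack of maps $u\colon\PP^1\to\cB$ with a {\em framing}, by which is meant an
isomorphism of $u(\infty)$ with $F_0.$ The {\em degree} of $u$ is that of $u^*\cD.$ By~(\ref{e8}) it is
$c_2(\ad F)/60,$ where $F$ is the corresponding bundle on $\PP^1\times P.$

\begin{lemma}\label{L6}
The maps of degree $b$ form a smooth algebraic space of dimension $b,$ and evaluation $\cN\times\Aone\to\cB$ is
smooth. The pairs $(u,x)$ for which
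\begin{equation}\label{e9}
\mult_xu^*\cD>\max(2,\mult_{u(x)}\cD)
\end{equation}
have codimension at least three. At a general point of each component of $\cN$ the divisor $u^*\cD$ is reduced, and the
map $u\mapsto u^*\cD$ is \'etale. The same holds with any other degree in place of $b.$
\end{lemma}
\proof An automorphism of $u$ that preserves the framing is trivial on the connected complement of $u^*\cD,$ and hence
everywhere. The pullback of the tangent complex is generically acyclic, so it is a torsion sheaf $\cK$ of length $b.$ The
tangent space of $\cN$ is $H^0(\cK),$ and the obstruction space $H^1(\cK)$ is zero.

Since $H^1(\cK(-nx))=0$ for every $n,$ the map that takes $u$ to its jet of any given order at $x$ is smooth. In particular
evaluation is smooth. In a smooth chart of $\cB,$ a jet satisfying~(\ref{e9}) either has contact of order at least three with
a smooth point of $\cD,$ or is based at a singular point of $\cD$ and has its derivative in the tangent cone. Both conditions have
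codimension at least three.

The inverse image of $\cD$ in $\cN\times\Aone$ is reduced, so its general fibre over $\cN$ is reduced. For such a $u$ the space
$H^0(\cK)$ is the sum of the normal lines to $\cD$ at the $b$ points of $u^*\cD.$ This gives the assertion that the map is
\'etale. \qed

\section{The ruled surface $\Sigma$}\label{S5}
Complete families are obtained by exchanging the roles of the two factors of $\PP^1\times P.$ The description of framed bundles by
based maps to a loop Grassmannian is due to Atiyah~\cite{A}, and the completion of spaces of such maps by allowing common zeros is
used as in Braverman, Finkelberg and Gaitsgory~\cite{BFG}.

\begin{theorem}\label{T2}
A general point of $\cH_{6,g}$ occurs as a fibre in data of the following kind. There is a line bundle of degree $k>0$ on a smooth
complete curve $B,$ with projective completion $\Sigma.$ There is a reduced complete curve $D$ in the line bundle, of degree $b$ over
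$B,$ and an unramified six-sheeted covering of $\Sigma-D.$ Moreover:
\begin{enumerate}
\item[(i)] at each $p\in D$ the fibre meets $D$ with multiplicity $j_p\le\max(2,\mult_pD)$;
\item[(ii)] the sum of the Milnor numbers of the singular points of $D$ is $b^2k/2.$
\end{enumerate}
\end{theorem}
\proof For $q\in P$ let $\Gr_q$ be the affine Grassmannian of modifications of the trivial $G$-bundle at $q.$ It is a union of
projective varieties, embedded by the generator $\cO(1)$ of its Picard group. The inverse of the determinant of cohomology of the
adjoint bundle is $\cO(60)$ (see~\cite{LaS}). The stabilizer $\Gamma_q$ acts on $\Gr_q$ through its action on $F_0.$

Let $M_q^n$ be the space of maps of degree $n$ from $\PP^1$ to the fixed locus of $\Gamma_q$ that send $\infty$ to the base point. Such
a map modifies $F_0$ along the orbit $\Gamma q,$ and gives a point of $\cN$ of degree $n|\Gamma q|.$ Modifications along distinct orbits
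can be made simultaneously. If $|\Gamma_q|\le3$ then $M_q^n$ is not empty. Indeed, let $z$ be a coordinate at $q$ on which $\Gamma_q$
acts by a character. There is a root vector $X$ such that $X/z$ is invariant, and $x\mapsto\exp(X/x^nz)$ extends to an $n$-fold covering
of a line in $\Gr_q.$

Conversely, suppose that the bundle $F$ of a point $u$ of $\cN$ is trivial on $\PP^1\times\{q\}$ for general $q.$ This is an open
condition. The first direct image on $P$ of $\ad F\otimes\cO_{\PP^1}(-\infty)$ is then a torsion sheaf, and we write its divisor as $60J.$
Away from $J$ the framing extends uniquely to an isomorphism of $F$ with $F_0.$ Thus $u$ arises from a unique collection of maps in the
spaces $M_q^{n_q},$ with one $q$ from each orbit in $J.$ The multiplicity of $J$ at $q$ is $n_q,$ since both are $c_2(\ad F')/60$ for the
bundle $F'$ that is modified at the single point $q.$ The torsion sheaf is annihilated at $q$ by $z^{60n_q},$ so the isomorphism has a pole
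of order at most $60n_q$ in the adjoint representation. The maps in $M_q^n$ therefore lie in a fixed projective variety, and the points $u$
of a given degree form a space of finite type.

Since $b\ge30$ is divisible by $10,$ there are integers $n_2\le1,$ $n_3\le2$ and $m,$ all nonnegative, with
$$b=30n_2+20n_3+60m.$$
By considering degrees modulo $60,$ every invariant effective divisor of degree $b$ on $P$ is the sum of $n_2Q_2+n_3Q_3$ and the pullback of
an effective divisor of degree $m$ on $P/\Gamma.$ Let $\cM$ be the open subset of $\cN$ on which $J$ is the sum of $n_2Q_2+n_3Q_3$ and $m$
distinct free orbits. The map $u\mapsto J$ takes $\cM$ onto the $m$-dimensional space of such divisors. Its general fibre
$$M=\prod_qM_q^{n_q}$$
is smooth of dimension $b-m.$

The coverings obtained from $M$ are connected. For the centralizer of $\rho(\Gamma_q)$ is connected, contains $Z,$ and acts on $M_q^{n_q}.$
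A change of framing by an element of $Z$ therefore preserves each component of $M.$ The monodromy group is constant on the part of that
component where $u^*\cD$ is reduced, so it is normal in $Z.$ It contains a transposition, so it is $\symgp_6.$ By Lemma~\ref{L6}, the
coverings obtained from the general fibres $M$ are dense in $\cH_{6,g}.$

We next find complete curves. Choose projective coordinates in which the base point of $\Gr_q$ is $(1:0:\cdots:0).$ A map in $M_q^n$ is then a
list of polynomials in $x$ with no common zero, the first monic of degree $n$ and the others of smaller degree. The action of $\CC^*$ on $x$ gives
their coefficients positive weights, so the closure of $M_q^n$ in the space of coefficients is a cone. By Lemma~\ref{L6}, its points with exactly
$i\ge1$ common zeros form a set of dimension at most
$$(n-i)|\Gamma q|+i\le n|\Gamma q|-19.$$
On the other hand, every component of $M_q^{n_q}$ has dimension at least $n_q|\Gamma q|-1.$ This follows from the description of $M$ applied to the
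single orbit $\Gamma q,$ for which $m\le1.$ Hence $M$ has a complement of codimension at least two in the product $\overline M$ of these cones.

The points of $M$ with a nontrivial stabilizer in $\CC^*$ also have codimension at least two. They occur only when $b=40,$ and are then the
composites of $x\mapsto x^2$ with points of $\cN$ of degree $20.$ A general complete intersection curve $B$ in a component of the projective variety
$(\overline M-\{0\})/\CC^*$ is therefore the quotient of a $\CC^*$-torsor $\widehat B\subset M.$ Let
$$\Sigma=(\widehat B\times\PP^1)/\CC^*.$$
This is the projective completion of a line bundle of degree $k>0$ on $B.$ Evaluation gives a map $\Sigma\to\cB,$ and we let $D$ be the pullback of
$\cD.$ It is disjoint from the section at infinity, so $D^2=b^2k.$

By Lemma~\ref{L6}, the inverse images of the points of $\cB$ divide $\cM\times\Aone$ into finitely many smooth strata of the expected codimensions.
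By generic smoothness for the choice of $J,$ and Bertini's theorem for the choice of $B,$ the surface $\Sigma$ is transverse to all of them and avoids
the set defined by~(\ref{e9}). Thus $\Sigma\to\cB$ is smooth, $D$ is reduced, and (i) holds.

It remains to prove (ii). The pullback of the tangent complex of $\cB$ is the sheaf
$$\cK=(R^1p_*\ad F)^\Gamma=T_\Sigma/T_{\Sigma/\cB}.$$
The bundle $T_{\Sigma/\cB}$ is contained in the bundle of vector fields tangent to $D,$ and has the same determinant, so the two are equal. Hence $\cK$
is the subsheaf of $\cO_D(D)$ defined by the Jacobian ideal, and
$$\ch_2(\cK)=\frac12D^2-\tau,$$
where $\tau$ is the sum of the Tjurina numbers of $D.$

We show from~(\ref{e8}) that $\ch_2(\cK)=0.$ First, $\ch_3(\ad F)=0$ because $\ad F$ is self-dual. Second, $F$ is trivial on $\Sigma\times\{q\}$ for $q$
outside $J,$ so $\ch_2(\ad F)$ has degree $0$ on $\Sigma\times\{q\}$ for every $q.$ This disposes of the first term of~(\ref{e8}). The eigenbundles at $Q_5$
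are trivial, since $Q_5$ does not meet $J.$ At $Q_2$ and $Q_3$ the centralizers have simple Lie algebras, so $\ch_2$ of each eigenbundle is a multiple of
$\ch_2(\ad F)$ on $\Sigma\times\{q\},$ and vanishes. Thus $\tau=b^2k/2.$

Finally, at a singular point of $D$ the surface $\Sigma$ is a miniversal deformation of a point of $\cB.$ The cocharacter $\xi$ of that point acts on the
formal miniversal deformation with weights of one sign, and preserves $D.$ The singularity is therefore weighted homogeneous, and its Milnor and Tjurina
numbers are equal. \qed

\section{The proof of Theorem~\ref{T1}}
We now combine Theorem~\ref{T2} with the inequalities of Section~\ref{S3}.

\medskip
\proof For a curve that meets $U,$ the inequality $\delta\le(6+10/g)\lambda$ follows from~(\ref{e5}) and Lemmas~\ref{L1}, \ref{L3} and~\ref{L4}.

Take data as in Theorem~\ref{T2} with a fibre in $U.$ After a finite base change they give a curve in $\Hbar.$ We divide all degrees and thicknesses by
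the degree of this base change. We shall show that every term on the right of~(\ref{e5}) is zero.

Let $p$ be a point of $D$ with $j_p\ge2,$ and let $x_1(s),\ldots,x_{j_p}(s)$ be the Puiseux series of $D$ at $p,$ where $s$ is a coordinate on $B.$ A
{\em cluster} at $p$ is a set of two or more indices of the form $\{i:\ord(x_i-x_l)\ge y\},$ with $y>0.$ Let $j$ be its size, and let $t$ be the length of
the interval of values of $y$ that give it. The nodes of the stable pointed lines correspond to the clusters with $j\le b-2,$ and $t$ is the thickness,
except that two complementary clusters give a single node and their values of $t$ are added.

The order of the discriminant at $p$ is the sum of $tj(j-1)$ over the clusters at $p.$ By Teissier's lemma~\cite{T} it is also the sum of $j_p-1$ and the
Milnor number at $p.$ The discriminant has total degree $b(b-1)k.$ Writing $\sum'$ for a sum over all clusters, we obtain from (ii)
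\begin{equation}\label{e10}
{\sum}'tj(j-1)=b(b-1)k,\qquad \sum_p(j_p-1)=\frac12{\sum}'tj(j-1)-\frac{bk}2.
\end{equation}
Then, from~(\ref{e1}),
$$\psi\le{\sum}'t\,\frac{j(b-j)}{b-1}={\sum}'tj-bk.$$
Let $\ell=2(v_1+v_2)$ for a cluster with $j\le3,$ and let $\ell=0$ for the others. Since $v_1,v_2\ge0,$ it follows from Lemma~\ref{L3} and~(\ref{e10}) that
\begin{equation}\label{e11}
0\le2\Theta_1+2\Theta_2\le\sum_p\left(j_p-1-\sum_{{\rm clusters\ at\ }p}t\left(\frac{j(j-2)}2+\ell\right)\right).
\end{equation}

If $j_p=2$ then $D$ has a local equation $x^2=s^n,$ and $t=n/2.$ The two transpositions at $p$ satisfy the braid relation of length $n,$ so the order $r$ of their
product divides $n.$ By~(\ref{e4}) the term of~(\ref{e11}) for $p$ is $1-n/r\le0.$

If $j_p\ge3$ then, by (i), the fibre is not tangent to $D$ at $p.$ The cluster of size $j_p$ therefore has $t\ge1.$ The term for $p$ is then negative if $j_p\ge4.$ For
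$j_p=3$ it is negative provided that $v_1+v_2>1/4.$ Now~(\ref{e3}) gives $v_1+v_2\ge9/8-\epsilon_1-\epsilon_2,$ which is $3/4,$ $3/8$ or $5/12$ when $\sigma$ has type
$(2),$ $(4)$ or $(3,2).$ In the remaining case the three transpositions are disjoint. The additivity in the proof of Lemma~\ref{L4} then gives $Q=3/2,$ so $v_2=3/5.$

It follows from~(\ref{e11}) that no $j_p$ exceeds $2$ and that $\Theta_1=\Theta_2=0.$ Every node has $j=2,$ so~(\ref{e5}) and Lemma~\ref{L4} give
$$\sum_\nu t\eta=\left(6+\frac{10}g\right)\lambda.$$
Also, from Lemma~\ref{L1}, (\ref{e1}), (\ref{e4}) and~(\ref{e10}),
$$\lambda=\lambda+\Theta_1=\frac9{40}\psi-\frac25\sum_\nu t=\frac{gbk}{20}>0.$$

It remains to show that $\delta=\sum_\nu t\eta.$ Every fibre of $\pi$ is a main line with leaves attached. A node has $\eta\ne0$ only if $\sigma$ is the identity. In that
case the six-sheeted curve $C$ has, over the leaf, four tails and one rational bridge with two nodes of thickness $t.$ It suffices to show that removing the bridge does not
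disconnect $C.$

Take $a=1$ and $N=0$ in Lemma~\ref{L1}. By~(\ref{e4}) the right side of~(\ref{e2}) is $\Theta_1=0.$ The left side is the length of the torsion sheaf
$R^1\pi_*(\cE_1\otimes L),$ so $\cE_1\otimes L$ has no cohomology on any fibre. Thus every section of the pullback of $L$ to $C$ comes from the base. Since $L$ has positive
degree on the main line, it has a nonzero section on the fibre that vanishes on the given leaf. If the bridge disconnected $C,$ we could take the pullback of this section on one
side of the bridge and zero on the other. That would be a section not coming from the base, a contradiction.

Hence the stable curves have no separating nodes, and $\delta=(6+10/g)\lambda$ with $\lambda>0.$ These curves pass through a general point of $\cH_{6,g},$ so
$s_{6,g}=6+10/g.$ \qed

\end{document}
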